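\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[plainpages=false]{hyperref}
\numberwithin{equation}{section}
\newcommand{\na}{\nabla}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Bry}{\mathrm{Bry}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Sph}{\mathbb S}
\newcommand{\RR}{\mathbb R}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{rem}[prop]{Remark}

\begin{document}

\title[Steady solitons with non-abelian symmetry]{Classification of four-dimensional steady gradient Ricci solitons with non-abelian symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the complete, simply connected, non-Ricci-flat steady gradient Ricci solitons of dimension four on which $SO(3)$ acts with two-dimensional principal orbits. They are the Bryant soliton, the product of the three-dimensional Bryant soliton with a line, Lai's solitons, and Ivey's solitons on $\RR^2\times\Sph^2$. No assumption is made on curvature, collapsing or asymptotics. Combined with the cohomogeneity one theorem of Deng and Wang, this classifies all non-Ricci-flat $\kappa$-noncollapsed four-dimensional steady solitons with a non-abelian compact connected group of isometries.
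\end{abstract}

\maketitle

\section{Introduction}

A steady gradient Ricci soliton is a complete connected Riemannian manifold $(M,g)$ with a smooth function $f$ satisfying
\begin{equation}\label{eq:steady}
 \Ric+\na^2f=0 .
\end{equation}
It is $\kappa$-noncollapsed if each ball of radius $r$ on which $|\Rm|\le r^{-2}$ has volume at least $\kappa r^{\dim M}$. Noncollapsed steady solitons model slowly forming singularities of the Ricci flow. In dimension three the only nonflat one is the Bryant soliton $\Bry^3$ \cite{Bryant}, by Brendle's theorem \cite{Bre13}.

Dimension four is richer. Besides $\Bry^4$ and $\Bry^3\times\RR$, there are Lai's positively curved solitons with $\mathbb Z_2\times O(3)$-symmetry \cite{Lai} and Appleton's $U(2)$-invariant solitons on the line bundles $\mathcal O(-k)$, $k\ge3$ \cite{App}. Ivey \cite{Ivey} found a one-parameter family of collapsed examples on $\RR^2\times\Sph^2$; see also \cite{BDW}.

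The tangent flow at infinity of a non-Ricci-flat steady singularity model in dimension four is a quotient of $\Sph^3\times\RR$ or of $\Sph^2\times\RR^2$ \cite{BCDMZ}. For the first type there are results with no curvature hypothesis. Chan and Lai \cite{CL} showed that a soliton asymptotic to $\Sph^3\times\RR$ is $\Bry^4$, removing the positivity assumption from \cite{Bre14}. Deng and Wang \cite{DW} classified the noncollapsed solitons of cohomogeneity one; for the uniqueness of Appleton's solitons within his ansatz see also \cite{RT,Law}.

For the second type, the known classification results assume nonnegative curvature. Fang \cite{F1} proved $O(3)$-symmetry for noncollapsed solitons with positive curvature operator. Fang \cite{F2} and Deng \cite{Deng} then classified these solitons, and Deng's theorem covers nonnegative sectional curvature. Even the studies of $O(3)$-symmetric solitons in \cite{MMS,HHS} start from this sign condition. The Hamilton--Ivey estimate, which provides the sign in dimension three, fails in dimension four.

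In this paper, we remove the curvature hypothesis whenever the symmetry group is not abelian.

\begin{theo}\label{thm:main}
Let $(M^4,g,f)$ be a non-Ricci-flat $\kappa$-noncollapsed steady gradient Ricci soliton. Suppose that a non-abelian compact connected Lie group acts almost effectively by isometries. Then, up to scaling, $(M,g)$ is one of the following:
\begin{enumerate}[label=\textup{(\roman*)}]
\item the Bryant soliton $\Bry^4$;
\item the product $\Bry^3\times\RR$;
\item one of Lai's solitons;
\item Appleton's noncollapsed soliton on $\mathcal O(-k)$ for some $k\ge3$, or its free $\mathbb Z_2$-quotient when $k$ is even.
\end{enumerate}
\end{theo}

Such a group contains a subgroup locally isomorphic to $SU(2)$, whose principal orbits have dimension three or two. In the first case the soliton equation is a system of ODEs, and the theorem is due to Deng and Wang. In the second case it is a system of PDEs on a surface. We settle this case even without the noncollapsing assumption.

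\begin{theo}\label{thm:so3}
Let $(M^4,g,f)$ be a simply connected non-Ricci-flat steady gradient Ricci soliton. Suppose that $SO(3)$ acts by isometries with two-dimensional principal orbits. Then exactly one of the following occurs.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The action has a fixed point. Then $g$ has nonnegative curvature operator and is $\kappa$-noncollapsed for some $\kappa>0$. Up to scaling, it is $\Bry^4$, $\Bry^3\times\RR$, or one of Lai's solitons.
\item The action has no fixed point. Then $M=\RR^2\times\Sph^2$ and
\begin{equation}\label{eq:ivey}
 g=dt^2+b(t)^2d\theta^2+\phi(t)^2g_{\Sph^2},
\end{equation}
so $g$ is one of Ivey's solitons. It is not $\kappa$-noncollapsed for any $\kappa>0$.
\end{enumerate}
\end{theo}

By Lai's solitons we mean, as in \cite{Deng,F2}, the positively curved, non-rotationally symmetric limits of the paths of expanders in \cite{Lai}. By Ivey's solitons we mean the complete non-Ricci-flat steady solitons of the form \eqref{eq:ivey} on $\RR^2\times\Sph^2$. Up to scaling, each family depends on one real parameter.

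Theorem \ref{thm:so3} is an analogue for steady solitons of Birkhoff's theorem, which says that a Ricci-flat metric with this symmetry is locally flat or Schwarzschild. Here the equations do not reduce locally to ODEs, as Lai's examples show, and completeness is essential. Warped product shrinkers over noncompact surfaces were studied by Isenberg, Knopf, Ma and \v{S}e\v{s}um \cite{IKMS}.

Ivey's solitons have some negative isotropic curvature, so the proof of (i) has to distinguish them from Lai's. We do this with the weighted area $4\pi e^{\ell}$ of the orbits. The function $\ell$ is strictly convex on the orbit space wherever $|\na\ell|<1$. Hence either $|\na\ell|\ge1$ everywhere, or $\ell$ is proper with a single critical point. In the first case, integration along the gradient lines of $\ell$ bounds one isotropic curvature from above. This bound is what allows a maximum principle to show that the other one is nonnegative. A theorem of Cao and Xie \cite{CX} then gives $\Rm\ge0$, and Deng's classification applies. In the second case, we prove a maximum principle for $|d\phi\wedge df|/\sqrt{Re^f}$, where $\phi$ is the radius of the orbits. This quantity vanishes at infinity, hence everywhere, and the extra circle symmetry follows.

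\begin{rem}
We do not prove the classification without symmetry. In particular, we do not decide whether every steady soliton with tangent flow $\Sph^2\times\RR^2$ is $SO(3)$-invariant. Theorem \ref{thm:main} shows that any further noncollapsed non-Ricci-flat example can have only tori as compact connected groups of isometries.
\end{rem}

Section 2 contains the reduced equations and the results that we quote. In Section 3 we prove the dichotomy for $\ell$. Section 4 treats the first branch, and Sections 5 and 6 treat the second. The two theorems are deduced in Section 7. Some calculations are collected in Appendix A.

\section{Preliminaries of \texorpdfstring{$SO(3)$}{SO(3)}-invariant steady solitons}

In Sections 2--6, $(M,g,f)$ satisfies the hypotheses of Theorem \ref{thm:so3}. Then $M$ is noncompact, and $R>0$ by \cite{Chen} and the strong maximum principle. Averaging over the group, we may take $f$ invariant \cite[Lemma 2.1]{DW}. Put $L=\Delta-\ip{\na f}{\na\,\cdot\,}$. After scaling, the standard identities are
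\begin{equation}\label{eq:ids}
 R+|\na f|^2=1,\quad Lf=-1,\quad \na R=2\Ric(\na f),\quad LR=-2|\Ric|^2 .
\end{equation}

Let $\Gamma$ be the fixed set of $SO(3)$. At a point of $\Gamma$ the isotropy representation is $\RR\oplus\RR^3$. So $\Gamma$ has codimension three, and $M\setminus\Gamma$ is connected and simply connected. All orbits in $M\setminus\Gamma$ are two-dimensional. The fixed set $\Sigma$ of a subgroup $SO(2)$ is a complete totally geodesic surface which meets every orbit orthogonally, and the natural map $(\Sigma\setminus\Gamma)\times\Sph^2\to M\setminus\Gamma$ is a double covering. Thus $\Sigma\setminus\Gamma$ consists of two isometric copies of a surface $B\cong\RR^2$, and
\[
 M\setminus\Gamma=B\times\Sph^2,\qquad g=g_B+\phi^2g_{\Sph^2}.
\]
We identify invariant functions with functions on $B$. Their gradients and Hessians are taken on $B$. Set
\[
 u=\log\phi,\qquad \sigma=|\na u|,\qquad z=|\na\phi|^2,\qquad \ell=2u-f,\qquad s=|\na\ell| .
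\]
On invariant functions, $L=\Delta_B+\ip{\na\ell}{\na\,\cdot\,}$.

Let $K$ be the Gauss curvature of $B$, and define
\[
 S=\frac{1-z}{\phi^2},\quad H=-\frac{\na^2\phi}{\phi},\quad A=\tr H,\quad E=K+S,\quad T=A+S .
\]
If $H_1,H_2$ are the eigenvalues of $H$, the curvature operator is diagonal with eigenvalues $K,S,H_1,H_1,H_2,H_2$. Its diagonal blocks on $\Lambda^+$ and $\Lambda^-$ both have eigenvalues $E/2,A/2,A/2$. In particular, $g$ has nonnegative isotropic curvature if $E\ge0$ and $A\ge0$. The functions $\phi,z,E,A$ extend continuously to $\Gamma$, where $\phi=0$, $z=1$ and $E=A=R/6$.

The Ricci curvature along the orbits is $T$. Writing $\rho=\Ric|_{TB}$, equation \eqref{eq:steady} becomes
\begin{equation}\label{eq:reduced}
 \rho=Kg_B+2H=-\na^2f,\qquad T=-\ip{\na u}{\na f},
\end{equation}
and $R=\tr\rho+2T=2E+4A$.

\begin{lem}\label{lem:ids}
On $B$ we have
\begin{gather}
 \na^2\ell=Kg_B-2\,du\otimes du,\qquad Lu=\phi^{-2},\qquad L\phi^2=2+4z,\label{eq:hess}\\
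 s^2=1+4\phi^{-2}-2E,\qquad K=\tfrac12(1-s^2)+2\sigma^2+S,\label{eq:s}\\
 \na E=K\na f-2(E-A)\na u,\label{eq:dE}\\
 Lz=2|\na^2\phi|^2+2\ip{\na u}{\na z}+2\sigma^2(z-1),\label{eq:Lz}\\
 -LE=2K^2+2S^2+2A^2-4\sigma^2(E-A),\label{eq:LE}\\
 -LA=2EA+2|H|^2+2\sigma^2(E-A).\label{eq:LA}
\end{gather}
\end{lem}

The proof is in Appendix A. Identity \eqref{eq:dE} is modelled on the formula for the gradient of the Misner--Sharp mass in general relativity. In the positively curved case, a function whose $f$-derivative at fixed $\phi$ is $\pm K$ is used in \cite{Deng}, and the Weyl scalar, which is a multiple of $E-A$, is studied in \cite{F2}.

Let $r$ be the distance from a point of $M$. Since $|\na f|\le1$, the comparison theorem of Wei and Wylie \cite{WW} gives $Lr\le 1+3/r$ in the barrier sense. By Calabi's trick we may treat $r$ as smooth in maximum principle arguments. The next lemma is an elliptic form of Chen's localization \cite{Chen}.

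\begin{lem}\label{lem:mp}
Let $w$ be continuous on $M$ and smooth on $\{w>0\}$. Suppose that on this set $Lw\ge w^2-C|\na w|^2/w-C|\na w|$. Then $w\le0$.
\end{lem}

\begin{proof}
For $r_0\ge1$, take a cutoff function $\eta(r)$ which equals $1$ for $r\le r_0$ and $0$ for $r\ge2r_0$, with $|\na\eta|^2\le C\eta/r_0^2$ and $L\eta\ge-C/r_0$. At a positive maximum of $\eta w$ we have $\na w=-w\na\eta/\eta$, and so
\[
 0\ge L(\eta w)\ge\eta w^2-C'w/r_0 .
\]
Hence $\eta w\le C'/r_0$ on $M$. Let $r_0\to\infty$.
\end{proof}

\begin{lem}\label{lem:SE}
We have $z\le1$, $S\ge0$ and $E\ge0$.
\end{lem}

\begin{proof}
The function $w=(z-1)/(1+\phi^2)$ vanishes on $\Gamma$. Put $D=\sigma^2-(1+\phi^2)^{-1}$. By \eqref{eq:Lz} and \eqref{eq:hess},
\[
 Lw\ge 2Dw+2\,\frac{1-\phi^2}{1+\phi^2}\ip{\na u}{\na w}\ge2Dw-2\sigma|\na w| .
\]
Where $w>0$ we have $D\ge w$ and $\sigma\le\sqrt D+1$. Therefore $Lw\ge w^2-|\na w|^2/w-2|\na w|$, and Lemma \ref{lem:mp} gives $z\le1$, that is, $S\ge0$.

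The set $\{E<0\}$ does not meet $\Gamma$, and $A>0$ on it because $R>0$. There \eqref{eq:LE} gives $L(-E)\ge2K^2+2S^2\ge E^2$. Apply Lemma \ref{lem:mp} to $-E$.
\end{proof}

We will use three known theorems. The first applies to the eternal flow generated by a steady soliton.

\begin{theo}[{Cao--Xie \cite[Theorem 1.1]{CX}}]\label{thm:CX}
A complete four-dimensional ancient Ricci flow with nonnegative isotropic curvature has nonnegative curvature operator.
\end{theo}

\begin{theo}[{Deng \cite{Deng}; see also Fang \cite{F1,F2}}]\label{thm:Deng}
A $\kappa$-noncollapsed four-dimensional steady gradient Ricci soliton with nonnegative sectional curvature is, up to scaling, $\RR^4$, $\Bry^3\times\RR$, $\Bry^4$ or one of Lai's solitons.
\end{theo}

\begin{theo}[{Deng--Wang \cite[Theorem 1.1]{DW}}]\label{thm:DW}
Suppose that a compact connected Lie group acts almost effectively, isometrically and with cohomogeneity one on a non-Ricci-flat $\kappa$-noncollapsed four-dimensional steady gradient Ricci soliton. Then the soliton is as in \textup{(i)} or \textup{(iv)} of Theorem \ref{thm:main}.
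\end{theo}

\section{The dichotomy for the weighted area}

Orient $B$, and let $X^\perp$ be the rotation of $X$ by $\pi/2$. Where $s>0$ we use the frame $e_1=\na\ell/s$, $e_2=e_1^\perp$. Subscripts on $u$, $f$, $\rho$ denote components in this frame. Then
\begin{equation}\label{eq:frame}
 2u_1=s+f_1,\qquad 2u_2=f_2,\qquad R+f_1^2+f_2^2=1 .
\end{equation}
A \emph{descending curve} is a maximal forward integral curve of $-e_1$, and a prime denotes the derivative along it. If its length is finite, it ends at a critical point of $\ell$ or on $\Gamma$.

\begin{prop}\label{prop:dich}
Exactly one of the following holds.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $s\ge1$ everywhere on $B$.
\item $\Gamma=\emptyset$, and $\ell$ is proper and bounded below. Its only critical point is a nondegenerate minimum $o$. Moreover, $\inf\phi>0$ and $\liminf s\ge1$ at infinity.
\end{enumerate}
\end{prop}

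\begin{proof}
By \eqref{eq:hess}, \eqref{eq:s} and $S\ge0$,
\[
 \na^2\ell\ge(K-2\sigma^2)g_B\ge\tfrac12(1-s^2)g_B .
\]
So every critical point of $\ell$ is a nondegenerate local minimum, and $s'\le-\frac12(1-s^2)$ along descending curves. If $s\le1-\delta$ at the initial point, the curve has length at most $2/\delta$. Since $|u'|\le1$ along it by \eqref{eq:frame}, it cannot reach $\Gamma$, and it ends at a critical point.

Suppose that (a) fails, so that there is a critical point $o$. Its basin $\mathcal U$ under the downward gradient flow is open. A boundary point $y\in B$ of $\mathcal U$ would lie in no basin, so $s\ge1$ along its descending curve. This curve stays in $\overline{\mathcal U}$, where $\ell\ge\ell(o)$. Hence it has finite length and ends on $\Gamma$. This is impossible, because $\ell\to-\infty$ at $\Gamma$. Thus $\mathcal U=B$ and $\ell\ge\ell(o)$, and so $\Gamma=\emptyset$.

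The set $\{s\le1-\delta\}$ lies within distance $2/\delta$ of $o$. This gives $\liminf s\ge1$, and also $\ell\ge\ell(o)+\frac12(d(o,\cdot)-4)$. Finally, $u'\le\frac12(1-s)$ along a descending curve. The right-hand side is nonpositive while $s\ge1$, and it is at most $-s'$ once $s<1$. Hence $u\ge u(o)-1$ on $B$.
\end{proof}

\section{The branch \texorpdfstring{$|\na\ell|\ge1$}{with no critical point}}

Throughout this section we assume alternative (a) of Proposition \ref{prop:dich}.

\begin{lem}\label{lem:Ebound}
We have $E\le2\phi^{-2}$ and $E\le\frac13$.
\end{lem}

\begin{proof}
The first bound follows from \eqref{eq:s}. By \eqref{eq:frame} and $s\ge1\ge|f_1|$, we have $u_1\ge\max(0,f_1)$. By \eqref{eq:reduced} and \eqref{eq:frame},
\[
 K=E+A-T=\tfrac12E+\tfrac14R+u_1f_1+\tfrac12f_2^2 .
\]
So along a descending curve, \eqref{eq:dE} gives
\begin{align}
 E'&=(3E-\tfrac12R)u_1-Kf_1\label{eq:E1}\\
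 &=(3E-\tfrac12R-f_1^2)u_1-(\tfrac12E+\tfrac14R+\tfrac12f_2^2)f_1 .\label{eq:E2}
\end{align}
Consider the set where $\Psi=\phi^2(3E-1)$ is positive. There $(\log\Psi)'=3E'/(3E-1)-2u_1$.

If $f_1\le0$, then \eqref{eq:E2} gives $E'\ge(3E-1)(u_1-\frac16f_1)$, and so $(\log\Psi)'\ge u_1-\frac12f_1=\frac12s$.

If $f_1>0$, we use $f_1\le u_1$. Since $K\le E$, \eqref{eq:E1} gives $E'\ge(2E-\frac12)u_1$, while \eqref{eq:E2} gives $E'\ge(\frac52E-1)u_1$. The average of these is $E'\ge\frac34(3E-1)u_1$, and so $(\log\Psi)'\ge\frac14u_1\ge\frac18s$.

Thus, if $\Psi>0$ at some point, then $\Psi$ grows exponentially along the descending curve from that point. As $\Psi\le6$, the curve has finite length and ends on $\Gamma$. But $\Psi=0$ on $\Gamma$, a contradiction.
\end{proof}

\begin{prop}\label{prop:A}
We have $A\ge0$. Consequently $g$ has nonnegative curvature operator.
\end{prop}

\begin{proof}
We use the scale-invariant quantities
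\[
 \xi=-\phi^2A,\qquad x=\phi^2E,\qquad d=x-1,\qquad k=\phi^2K=d+z,\qquad G=\phi^2|\na x|^2 .
\]
We know that $0\le z\le1$ and $0\le x\le2$, and $R>0$ gives $\xi\le x/2$. Let
\[
 \mathcal P=\phi^2\bigl(L-4\ip{\na u}{\na\,\cdot\,}\bigr).
\]
By \eqref{eq:hess}, $\mathcal P(\phi^2v)=\phi^4\bigl(Lv+2(S-\sigma^2)v\bigr)$ for every function $v$ on $B$. So \eqref{eq:LA}, \eqref{eq:LE} and $2|H|^2\ge A^2$ give
\begin{align}
 \mathcal P\xi&=\phi^4(2KA+2|H|^2+2\sigma^2E)\ge\xi^2-2k\xi+2zx,\label{eq:Pxi}\\
 -\mathcal Px&=2d(d-1)+4z(d+z-1)+2\xi^2-4z\xi .\label{eq:Px}
\end{align}
At points where $\xi>0$ and $d\le0$ we have $k\le z$, and hence
\begin{equation}\label{eq:easy}
 \mathcal P\xi\ge\xi^2 .
\end{equation}

\smallskip
\noindent\textbf{Claim.} \emph{At points where $\xi>0$ and $d>0$,}
\begin{equation}\label{eq:claim}
 -d\,\mathcal Px\le\tfrac12G,\qquad 2k-\frac{2zx}{\xi}-\tfrac34G\le\tfrac45\xi .
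\end{equation}

Put $\vartheta=\phi^2T=1-z-\xi$. By \eqref{eq:dE}, $\na x=\phi^2(K\na f+2A\na u)$. Therefore
\[
 G=k^2\phi^2|\na f|^2+4k\xi\vartheta+4\xi^2z,\qquad \phi^2\ip{\na x}{\na u}=-k\vartheta-2\xi z .
\]
Since $E\le\frac13$, we have $\phi^2|\na f|^2=\phi^2-2x+4\xi\ge x+4\xi$. Using $k+\vartheta=x-\xi$ and $k\ge d$ in the first identity, and Cauchy--Schwarz in the second, we obtain
\begin{equation}\label{eq:G}
 G\ge k^2x+4\xi d(x-\xi),\qquad k\vartheta\le\sqrt{zG}.
\end{equation}
Now $k^2\ge4dz$, $x\ge2d$ and $x-\xi\ge\xi$, so $G\ge8d^2z+4d\xi^2$. On the other hand, \eqref{eq:Px} gives $-\mathcal Px\le4dz+2\xi^2$. This proves the first inequality in \eqref{eq:claim}.

For the second, suppose first that $\xi\ge\frac13$. Then $\xi(x-\xi)\ge\frac13(x-\frac13)$, so $G\ge\frac73d^2+\frac89d$. Since $2zx/\xi\ge4z$,
\[
 2k-\frac{2zx}\xi-\tfrac34G\le\tfrac43d-\tfrac74d^2\le\tfrac{16}{63}\le\tfrac45\xi .
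\]
Suppose next that $\xi\le\frac13$. Then
\[
 2k-\frac{2zx}\xi\le2k-6zx=2d(1-3z)-4z .
\]
This is negative if $z\ge\frac13$. If $z<\frac13$, then $0<1-3z\le\sqrt3(\frac23-z)\le\sqrt3\,\vartheta$. By \eqref{eq:G} the right-hand side is then at most $2\sqrt{3zG}-4z\le\frac34G$. The claim follows.

\smallskip
Set $\Theta=1-\frac34d_+^2\in[\frac14,1]$ and $c=\sup_M\xi/\Theta\le4$. Suppose that $c>0$, and let $Y=\xi-c\Theta$. Then $\sup Y=0$ and $\xi\le c$. Where $\xi>0$ and $d>0$, the first inequality in \eqref{eq:claim} gives $\mathcal P\Theta=-\frac32d\,\mathcal Px-\frac32G\le-\frac34G$. Together with \eqref{eq:Pxi} and the second inequality, this yields
\begin{equation}\label{eq:PY}
 \mathcal PY\ge\xi\Bigl(\xi-2k+\frac{2zx}\xi+\tfrac34G\Bigr)\ge\tfrac15\xi^2 .
\end{equation}
Where $\xi>0$ and $d\le0$, the function $\xi-c$ touches $Y$ from below. So by \eqref{eq:easy}, $\mathcal PY\ge\frac15\xi^2$ holds in the barrier sense on all of $\{\xi>0\}$.

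Let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $[0,1]$ and $\chi'=1$ on $[2,\infty)$. The function $h=\log(1+\phi^2+\chi(r))$ is nonnegative and proper. Since $\sigma\le1/\phi$, we have $\mathcal P\phi^2\le2\phi^2$ and $\mathcal P\chi(r)\le C(\phi^2+\phi)$. Hence $\mathcal Ph\le C$ on $M\setminus\Gamma$.

For $\varepsilon>0$, let $p_\varepsilon$ be a maximum point of $Y-\varepsilon h$. Then $Y(p_\varepsilon)\to0$ as $\varepsilon\to0$. So for small $\varepsilon$ we have $\xi(p_\varepsilon)\ge c/8$, and in particular $p_\varepsilon\notin\Gamma$. At this point $\frac15(c/8)^2\le\mathcal PY\le C\varepsilon$, which is false for small $\varepsilon$. Thus $A\ge0$.

Since $E\ge0$ as well, $g$ has nonnegative isotropic curvature, and Theorem \ref{thm:CX} gives $\Rm\ge0$.
\end{proof}

\begin{prop}\label{prop:nc}
The set $\Gamma$ is nonempty, and $(M,g)$ is $\kappa$-noncollapsed for a universal $\kappa>0$.
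\end{prop}

\begin{proof}
By Proposition \ref{prop:A}, $K\ge0$ and $\phi$ is concave on $B$. If $\Gamma$ were empty, $B$ would be complete and the positive concave function $\phi$ would be constant. This contradicts $Lu>0$. So $\Gamma\neq\emptyset$, and $\Sigma$ is connected and noncompact. The Cohn-Vossen inequality for $\Sigma$ gives $\int_BK\le\pi$. A simple geodesic loop in $B\cong\RR^2$ would bound a disc of total curvature greater than $\pi$. Hence there is no such loop.

Now rescale, and suppose that $|\Rm|\le1$ on a unit ball with center $p$. On this ball $S\le1$, that is, $|\na\phi|^2\ge1-\phi^2$. Following the gradient of $\phi$, we find a point $(y,\theta)\in B\times\Sph^2$ within distance $\frac12$ of $p$ with $\phi(y)\ge\frac14$. The disc $D\subset\Sigma$ of radius $\frac18$ about $y$ lies in $B$. On it $0\le K\le1$ and $\phi\ge\frac12\phi(y)$.

If the injectivity radius of $\Sigma$ at $y$ were less than $\frac18$, then $D$ would contain a simple geodesic loop. So the area of $D$ is bounded below by a universal constant. The unit ball about $p$ contains the product of $D$ with the disc of radius $1/(8\phi(y))$ about $\theta$ in $\Sph^2$. Its volume is therefore bounded below by a universal constant.
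\end{proof}

\section{Asymptotic properties in the \texorpdfstring{$\RR^2\times\Sph^2$}{R2 x S2} branch}

In this section and the next we assume alternative (b) of Proposition \ref{prop:dich}. Then $B$ is complete, and $\gamma_c=\{\ell=c\}$ is a circle for each $c>\ell(o)$.

\begin{lem}\label{lem:bdd}
The curvature of $M$ and all its derivatives are bounded. So are $\na^iu$ and $\na^i\ell$ for $i\ge1$.
\end{lem}

\begin{proof}
Since $\inf\phi>0$, Lemma \ref{lem:SE} and \eqref{eq:s} bound $\sigma$, $s$ and $E$. The quantities $A$, $K$, $S$ and $H$ are linear combinations of $E$ and the components of $\Ric$. Hence $|\Rm|\le C(|\Ric|+1)$.

Let $w=|\Rm|-C_1R-C_2$. If $C_2$ is large, then $|\Rm|\le2C|\Ric|$ on $\{w>0\}$. On a steady soliton $L|\Rm|\ge-C_0|\Rm|^2$. So for large $C_1$, \eqref{eq:ids} gives $Lw\ge|\Rm|^2\ge w^2$ on $\{w>0\}$. By Lemma \ref{lem:mp} the curvature is bounded, and Shi's estimates bound its derivatives. The remaining bounds follow from $\na^2u=-H-du\otimes du$ and \eqref{eq:hess}.
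\end{proof}

\begin{lem}\label{lem:length}
We have $\int_B\sigma^2<\infty$. The area of $\{c\le\ell\le c+1\}$ and the length of $\gamma_c$ are bounded as $c\to\infty$.
\end{lem}

\begin{proof}
The metric $\hat g=e^\ell g_B$ is complete. By \eqref{eq:hess} its Gauss curvature is
\[
 e^{-\ell}\bigl(K-\tfrac12\Delta_B\ell\bigr)=e^{-\ell}\sigma^2\ge0 .
\]
The Cohn-Vossen inequality gives $\int_B\sigma^2\le2\pi$.

Outside a compact set $s\ge\frac12$. Integrating along descending curves, we get $d_{\hat g}(o,\cdot)\le4e^{\ell/2}+C$. By Bishop's inequality, $\{\ell\le c+1\}$ has $\hat g$-area at most $Ce^c$ for large $c$. So $\{c\le\ell\le c+1\}$ has bounded $g_B$-area. By the coarea formula, some level circle in this annulus has bounded length. The flow of $\na\ell/s^2$ maps level circles to level circles, and in unit time it changes lengths by a bounded factor. This proves the last assertion.
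\end{proof}

\begin{lem}\label{lem:decay}
At infinity, $\sigma$, $\phi^{-1}$, $|\Rm|$ and $|\na^2\ell|$ tend to $0$, and $s\to1$.
\end{lem}

\begin{proof}
The oscillation of $u$ on $\gamma_c$ is a Lipschitz function of $c$ for large $c$. Its square is at most $C\int_{\gamma_c}\sigma^2$, which is integrable in $c$. So this oscillation tends to zero.

Take a ray from $o$ in $B$, with arclength $t$, and let $m(t)$ be the geodesic curvature of the distance circles along it. Then $\dot m=-K-m^2$ and $\ddot\ell=K-2\dot u^2$. Hence
\[
 \frac{d}{dt}(m+\dot\ell)\le-2\dot u^2 .
\]
Since $K$ is bounded and $m$ exists for all $t>0$, the function $m$ is bounded below. So $\int^\infty\dot u^2\,dt<\infty$.

For fixed $N$, the annuli $\{|\ell-c|\le N\}$ have uniformly bounded diameter, and the ray crosses each of them. It follows that the oscillation of $u$ on these annuli tends to zero as $c\to\infty$. Interpolating with Lemma \ref{lem:bdd}, we get $\na u\to0$ and $\na^2u\to0$. Thus $H\to0$ and $\phi^{-2}=Lu\to0$, and so $S\to0$. Since $E\ge0$ and $\liminf s\ge1$, \eqref{eq:s} now gives $E\to0$ and $s\to1$. Hence $K\to0$, and \eqref{eq:hess} gives $\na^2\ell\to0$.
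\end{proof}

\begin{cor}\label{cor:coll}
$(M,g)$ is not $\kappa$-noncollapsed for any $\kappa>0$.
\end{cor}

\begin{proof}
Fix $r_0\ge1$ and take a ball of radius $r_0$ sufficiently far out. On it, $|\Rm|\le r_0^{-2}$ and $\phi$ varies by a factor of at most two. Its projection to $B$ has area at most $Cr_0$ by Lemma \ref{lem:length}, and it meets each orbit in area at most $Cr_0^2$. So its volume is at most $Cr_0^3$, where $C$ does not depend on $r_0$.
\end{proof}

\section{Rotational symmetry of the base}

The failure of rotational symmetry is measured by the Jacobian
\[
 J=\ip{\na\phi}{\na\ell^\perp}=\phi su_2=\tfrac12\phi sf_2 .
\]
Note that $|J|=|d\phi\wedge df|\le1$. The following lemma is proved in Appendix A.

\begin{lem}\label{lem:J}
Where $s>0$, we have
\begin{gather}
 \na J=-\tfrac12\phi\bigl(s\,\rho e_2+K\na f^\perp\bigr),\label{eq:dJ}\\
 LJ+\frac{2u_1}s\ip{\na f}{\na J}+\Bigl(\frac R2+\frac{\rho(\na f,e_1)}s\Bigr)J=0 .\label{eq:LJ}
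\end{gather}
\end{lem}

We compare $J$ with $\Phi=\sqrt{Re^f}$. Dividing a solution of a linearized equation by the scalar curvature is an idea of Anderson and Chow \cite{AC}, and the lower bound for $R$ below is a weak form of one in \cite{CLY}.

\begin{lem}\label{lem:Jdecay}
$J/\Phi\to0$ at infinity.
\end{lem}

\begin{proof}
Let $\alpha_*\ge0$ be the supremum of all $\alpha$ for which $e^{\alpha\ell}J$ is bounded. We claim that $\alpha_*>1$. By \eqref{eq:LJ} and Lemma \ref{lem:decay}, the function $v=e^{\alpha\ell}J$ satisfies
\begin{equation}\label{eq:v}
 \Delta_Bv+\ip{(1-2\alpha)\na\ell+o(1)}{\na v}+\bigl(\alpha^2-\alpha+o(1)\bigr)v=0
\end{equation}
at infinity, uniformly for bounded $\alpha$. Also $v$ has a zero on each $\gamma_c$, at a maximum point of $u|_{\gamma_c}$. Let $N$ bound the lengths of these circles for large $c$.

Suppose that $\alpha_*\le1$. Put $v_i=e^{(\alpha_*-1/i)\ell}J$ and $m_i(c)=\sup_{\ell\ge c}|v_i|$. Then $m_i(c)\to0$ as $c\to\infty$, but $m_i(c)$ is not $O(e^{-2c/i})$. So there is $c_i\ge i$ with
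\[
 m_i(c_i)\ge e^{-4N/i}\,m_i(c_i-2N)>0 .
\]
Choose $y_i$ with $\ell(y_i)\ge c_i$ and $|v_i(y_i)|=m_i(c_i)$. Pull back $v_i/v_i(y_i)$ by $\exp_{y_i}$ to the disc of radius $N$ in $\RR^2$. For large $i$ these functions are bounded by $e^{4N/i}$, and each has a zero within distance $N/2$ of the origin. The pulled-back metrics converge to the flat one.

By elliptic estimates, a subsequence converges to a function $v$ with $|v|\le1=v(0)$ which vanishes somewhere in the disc. By \eqref{eq:v}, $v$ solves an elliptic equation whose zeroth order coefficient is $\alpha_*^2-\alpha_*\le0$. This contradicts the strong maximum principle and proves the claim.

Fix $\beta\in(1,\alpha_*)$. Outside a compact set, $Le^{\beta f}=\beta(\beta|\na f|^2-1)e^{\beta f}\ge0$, while $LR\le0$. Also $u=o(\ell)$ by Lemma \ref{lem:decay}, so $f\to-\infty$. The maximum principle gives $R\ge ce^{\beta f}$ for some $c>0$. Since $f\ge-\ell-C$, we obtain $\Phi\ge c'e^{-\beta\ell}$, and the lemma follows.
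\end{proof}

\begin{lem}\label{lem:nomax}
The function $|J|/\Phi$ has no positive local maximum on $B$.
\end{lem}

\begin{proof}
Suppose that it has one, and work at that point. Orient $B$ so that $J>0$ there. Then $s>0$ and $f_2>0$, so $F=\na f$ is nonzero. In the orthonormal frame parallel to $(F,F^\perp)$, write
\[
 \rho=R\begin{pmatrix}\nu&\mu\\ \mu&n\end{pmatrix},\qquad 2T=R\tau,\qquad |F|^2=R\epsilon .
\]
Then $\nu+n+\tau=1$ and $\epsilon>0$. By \eqref{eq:ids},
\begin{gather*}
 \na\log\Phi=(\nu+\tfrac12)F+\mu F^\perp,\\
 -\frac{L\Phi}\Phi=\frac{|\Ric|^2}R+\bigl|(\nu-\tfrac12)F+\mu F^\perp\bigr|^2+\frac R2 .
\end{gather*}
At the maximum, $\na J=J\na\log\Phi$ and $LJ/J\le L\Phi/\Phi$. We insert this into \eqref{eq:LJ}, using $2u_1/s=1+f_1/s$ and $\rho(F,e_1)=R(\nu f_1-\mu f_2)$. After division by $R$, the result is $\mathcal E\le0$, where
\begin{gather*}
 \mathcal E=\nu^2+n^2+\tfrac12\tau^2+(2+\epsilon)\mu^2+\epsilon\bigl(\nu^2-2\nu-\tfrac14\bigr)-Z,\\
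 Z=\frac{\Lambda f_1-\mu f_2}s,\qquad \Lambda=\nu+\epsilon(\nu+\tfrac12).
\end{gather*}

By \eqref{eq:dJ}, the first order condition reads $s\,\rho e_2+KF^\perp=-sf_2\na\log\Phi$. Its inner products with $F$ and $F^\perp$ give
\begin{equation}\label{eq:crit}
 \Lambda f_2+\mu f_1=0,\qquad (1+\epsilon)\mu\,sf_2+n\,sf_1+K\epsilon=0 .
\end{equation}
The first equation implies $sf_1Z=R\epsilon\Lambda$ and $sf_2Z=-R\epsilon\mu$. Moreover, $2T=-sf_1-|F|^2$ by \eqref{eq:reduced} and \eqref{eq:frame}, that is, $sf_1=-R(\tau+\epsilon)$. Using this, and multiplying the second equation in \eqref{eq:crit} by $Z$, we find
\begin{equation}\label{eq:Z}
 (\tau+\epsilon)Z=-\epsilon\Lambda,\qquad KZ=R\bigl((1+\epsilon)\mu^2-n\Lambda\bigr).
\end{equation}
We now show that $\mathcal E>0$, which is a contradiction.

\smallskip
\emph{Case 1: $\tau\ge-\frac34\epsilon$.} Put $y=\epsilon/(\tau+\epsilon)\in(0,4]$. Then $Z=-y\Lambda$ and $\epsilon(1-y)=\tau y$, so
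\[
 \mathcal E\ge\nu^2+n^2+\tfrac12\tau^2+\epsilon(\nu-\tfrac12)^2+y\bigl(\nu(1-\tau)-\tfrac12\tau\bigr).
\]
If $\tau\le0$, this is at least $(1+y)\nu^2+y\nu n+n^2$. The last expression is positive, because $y^2<4(1+y)$ and $\nu+n\ge1$.

If $\tau>0$, then $y<1$ and $\epsilon\ge\tau y$. Hence
\[
 \mathcal E\ge\nu^2+n^2+\tfrac12\tau^2+y\bigl(\nu+\tau(\nu^2-2\nu-\tfrac14)\bigr).
\]
The right-hand side is affine in $y$ and positive at $y=0$. At $y=1$ it equals
\[
 (2+\tau)\nu^2-\nu+1-\tfrac94\tau+\tfrac32\tau^2\ge-\tfrac18+1-\tfrac{27}{32}>0 .
\]

\emph{Case 2: $\delta=-\tau>\frac34\epsilon$.} Since $S\ge0$,
\[
 K=\tfrac12\tr\rho-T+S\ge\tfrac12R(1+2\delta).
\]
Note that $1+\frac32\epsilon\le1+2\delta$. If $n<0$, then $\nu>1$ and $0<\Lambda\le(1+\frac32\epsilon)\nu$. If $n\ge0$, then $-n\Lambda\le-(1+\epsilon)n\nu$. In both cases $-n\Lambda\le(1+2\delta)(-n\nu)_+$. So the second equation in \eqref{eq:Z} gives
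\[
 Z\le2\mu^2+2(-n\nu)_+ .
\]
Finally, $\nu^2+n^2-2(-n\nu)_+\ge\frac12(\nu+n)^2$ and $\nu^2-2\nu-\frac14\ge-\frac54$. Therefore
\[
 \mathcal E\ge\tfrac12(1+\delta)^2+\tfrac12\delta^2-\tfrac53\delta=\delta^2-\tfrac23\delta+\tfrac12>0 . \qedhere
\]
\end{proof}

\begin{prop}\label{prop:ivey}
The metric $g$ has the form \eqref{eq:ivey}, and $f=f(t)$.
\end{prop}

\begin{proof}
Lemmas \ref{lem:Jdecay} and \ref{lem:nomax} give $J\equiv0$. Thus $\na u$ is parallel to $\na\ell$, and $u$ is constant on each circle $\gamma_c$. By \eqref{eq:hess}, $\na s^2$ is also parallel to $\na\ell$. So $s$ is constant on each $\gamma_c$, and the descending curves are geodesics ending at $o$. It follows that $\ell$, $u$ and $f$ depend only on $t=d(o,\cdot)$. By \eqref{eq:s}, so does $K$. Hence $g_B=dt^2+b(t)^2d\theta^2$ in geodesic polar coordinates about $o$.
\end{proof}

\section{Proofs of Theorems \ref{thm:so3} and \ref{thm:main}}

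\begin{proof}[Proof of Theorem \ref{thm:so3}]
We apply Proposition \ref{prop:dich}. In alternative (a), Propositions \ref{prop:A} and \ref{prop:nc} show that the action has a fixed point, that $\Rm\ge0$, and that $g$ is noncollapsed. Theorem \ref{thm:Deng} then gives (i). In alternative (b) there is no fixed point, and (ii) follows from Proposition \ref{prop:ivey} and Corollary \ref{cor:coll}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
A non-abelian compact connected Lie group receives a homomorphism from $SU(2)$ with finite kernel. So $SU(2)$ acts almost effectively on $M$. Since $SU(2)$ has no two-dimensional subgroup, the principal orbits have dimension three or two. In the first case, Theorem \ref{thm:DW} applies.

In the second case, we lift the action to the universal cover $\widetilde M$, which is again $\kappa$-noncollapsed. Every isotropy group contains a circle, and every circle in $SU(2)$ contains $-1$. So the action factors through $SO(3)$. By Theorem \ref{thm:so3}, $\widetilde M$ is $\Bry^4$, one of Lai's solitons, or $\Bry^3\times\RR$.

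In the first two cases $R$ has a unique maximum point. Every deck transformation fixes it, so $M=\widetilde M$. In the last case the deck group acts freely and properly on the line of tips. If it is nontrivial, it is generated by a translation of $\RR$ composed with an isometry of $\Bry^3$. At large distance $t$ from the tips we have $|\Rm|\le C/t$, while balls of radius at most $\sqrt t$ in $M$ would have volume $O(t^{3/2})$. This contradicts noncollapsing. Hence $M=\widetilde M$ here too.
\end{proof}

\appendix

\section{Calculations of the equations for \texorpdfstring{$E$, $A$ and $J$}{E, A and J}}

\begin{proof}[Proof of Lemma \ref{lem:ids}]
We have $\na^2u=-H-du\otimes du$. With \eqref{eq:reduced}, this gives the formula for $\na^2\ell$. Next,
\[
 \ip{\na u}{\na\ell}=2\sigma^2+T=\phi^{-2}+\sigma^2+A,\qquad \Delta_Bu=-A-\sigma^2 .
\]
So $Lu=\phi^{-2}$, and hence
\[
 L\phi=\frac{1+z}\phi,\qquad L\phi^2=2+4z,\qquad L\phi^{-2}=\phi^{-2}(4\sigma^2-2\phi^{-2}),\qquad L\ell=1+2\phi^{-2}.
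\]
The identity $s^2=4\sigma^2+4T+1-R$ gives \eqref{eq:s}. Differentiating it,
\[
 \na E=-4\phi^{-2}\na u-K\na\ell+2\ip{\na u}{\na\ell}\na u,
\]
which is \eqref{eq:dE}.

Let $L$ act on vector fields of $B$ as $\Delta_B+\na_{\na\ell}$. Since $Kg_B-\na^2\ell=2\,du\otimes du$, the Bochner formula is
\begin{equation}\label{eq:bochner}
 L\na v=\na Lv+2\ip{\na u}{\na v}\na u .
\end{equation}
Taking $v=\phi$ gives \eqref{eq:Lz}. Taking $v=\ell$ gives
\begin{align*}
 \tfrac12Ls^2&=K^2+(K-2\sigma^2)^2-4\phi^{-2}\ip{\na u}{\na\ell}+2\ip{\na u}{\na\ell}^2\\
 &=K^2+(K-2\sigma^2)^2+2(A+\sigma^2)^2-2\phi^{-4}.
\end{align*}
Now $-LE=\frac12Ls^2-2L\phi^{-2}$ by \eqref{eq:s}, and substituting $\phi^{-2}=S+\sigma^2$ yields \eqref{eq:LE}. Finally, \eqref{eq:LA} follows from $4A=R-2E$ and
\[
 -LR=2|\Ric|^2=4K^2+8KA+8|H|^2+4(A+S)^2 . \qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:J}]
Let $j=J/\phi=\ip{\na u}{\na\ell^\perp}=-\ip{\na u}{\na f^\perp}$. By \eqref{eq:hess},
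\[
 \na j=\na^2u(\na\ell^\perp)-K\na u^\perp=-H\na\ell^\perp-j\na u-K\na u^\perp .
\]
Since $2H=\rho-Kg_B$ and $2\na u-\na\ell=\na f$, this gives \eqref{eq:dJ}.

By \eqref{eq:bochner}, $L\na u=-2S\na u$ and $L\na f=-2T\na u$. The tensors $H$ and $\rho$ commute, so
\[
 Lj=-2Sj-2\sum_i\ip{\na_i\na u}{(\na_i\na f)^\perp}=-2Sj+2\rho(\na u,\na u^\perp).
\]
Using $L\phi=\phi(S+2\sigma^2)$, we obtain
\[
 LJ=-SJ+2\ip{\na u}{\na J}+2\phi\bigl((u_1^2-u_2^2)\rho_{12}+u_1u_2(\rho_{22}-\rho_{11})\bigr).
\]
By \eqref{eq:dJ}, the components of $\na J$ are
\[
 J_1=-\tfrac12\phi(s\rho_{12}-Kf_2),\qquad J_2=-\tfrac12\phi(s\rho_{22}+Kf_1),
\]
and by \eqref{eq:frame},
\[
 2\ip{\na u}{\na J}+\frac{2u_1}s\ip{\na f}{\na J}=\frac{4u_1^2}sJ_1+2u_2\Bigl(1+\frac{2u_1}s\Bigr)J_2 .
\]
Substitute these into the left-hand side of \eqref{eq:LJ}, with $J=\phi su_2$. The terms containing $\rho_{12}$ cancel, and the remaining terms add up to $(K-\tr\rho+\frac12R-S)J$. This vanishes, because $\tr\rho=2K+2A$ and $\frac12R=K+S+2A$.
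\end{proof}

\end{document}
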